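\documentclass[oneside,english]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Optimal interior Hessian estimates for sigma-2 equations]{Optimal interior Hessian estimates for sigma-2 equations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\sigma_2(D^2u)=f(x,u,Du)$ in $\R^n$, $n\ge2$, we bound $\log|D^2u|$ in the interior linearly by the oscillation of $u$ and the Dini integral of $f$. Both dependences are optimal. This extends and sharpens Qiu's three-dimensional estimate \cite{Qiu}.
\end{abstract}

\maketitle

\section{Introduction}

We study how large the Hessian can be at an interior point for a solution of
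\begin{equation}\label{eq:sigma2}
\sigma_2(D^2u)=f(x,u,Du)>0,\qquad \Delta u>0,
\end{equation}
in a ball of $\R^n$. Here $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues.

In the plane the interior estimate is due to Heinz \cite{Heinz}. For $\sigma_k$ with $k\ge3$ it is false, by the examples of Pogorelov \cite{Pog} and Urbas \cite{Urbas}. For \eqref{eq:sigma2} in $\R^3$ it was proved by Warren--Yuan \cite{WY3} when $f=1$ and by Qiu \cite{Qiu} when $f\in C^2$. Dimension four was settled by Shankar--Yuan \cite{SY4} and Fan \cite{Fan}, and solutions with convexity constraints were treated in \cite{GQ,MSY,SYsemi,M21}. In 2026 Li--Wu \cite{LW} obtained the estimate in every dimension for $f=1$, and indicated the extension to $f\in C^{1,1}$. Chen--Zhou--Zhu \cite{CZZ} then allowed H\"older continuous $f(x)$. Hung--Liu--Trudinger \cite{HLT} allowed $f(x,u,Du)$ to be merely Dini continuous in $x$. If $f$ is only bounded between positive constants, $C^{1,\alpha}$ estimates hold by Lyu \cite{Lyu} and He \cite{He}.

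Much less is known about the size of the bound. Let $f=1$ in $B_1$ and $G=\sup|Du|$. In dimension two $|D^2u(0)|\le C\exp(CG)$, and this is sharp \cite{WY2}. In dimension three Warren--Yuan \cite{WY3} obtained $C\exp(CG^3)$, which Wang--Yuan \cite{WangY} lowered to $C\exp(CG^2)$. For semiconvex solutions in any dimension, \cite{SYsemi} also gives a quadratic exponent. We know of no earlier estimate for general solutions with a linear exponent when $n\ge3$, even for $f=1$.

Our main result gives the linear exponent in all dimensions.

\begin{thm}\label{thm:main}
Let $n\ge2$ and let $u\in C^2(B_{10})$ be a bounded solution of \eqref{eq:sigma2} in $B_{10}\subset\R^n$. Suppose that for all $\xi,\xi'$ in the set $\{(x,u(x),Du(x)):x\in B_{10}\}$,
\[
1\le f(\xi)\le\Lambda,\qquad |f(\xi)-f(\xi')|\le\omega(|\xi-\xi'|),
\]
where $\omega$ is continuous and nondecreasing. Then
\begin{equation}\label{eq:main}
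\sup_{B_1}|D^2u|\le\exp\Big\{C\Big(1+\osc_{B_{10}}u+\int_0^1\frac{\omega(t)}{t}\,dt\Big)\Big\},
\end{equation}
where $C$ depends only on $n$ and $\Lambda$.
\end{thm}

The lower bound $1$ is a normalization, reached by multiplying $u$ by a constant. The theorem of \cite{Qiu} follows from the case $n=3$, $\omega(t)=Ct$. After scaling, solutions of $\sigma_2(D^2u)=1$ in $B_R$ satisfy
\[
|D^2u(0)|\le C(n)\exp\big(C(n)R^{-1}\textstyle\sup_{B_R}|Du|\big).
\]
The examples in the appendix show that, in every dimension, neither $\osc u$ nor the integral in \eqref{eq:main} can be replaced by a sublinear function of itself. They also show that no estimate holds for any concave $\omega$ whose integral diverges.

On the way we prove an estimate that needs no continuity modulus for the right-hand side. Its H\"older exponent does not depend on the dimension, and the linear exponent in its constant is again sharp.

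\begin{thm}\label{thm:holder}
Let $u\in C^2(B_{10})$ be bounded, with $\Delta u>0$ and $1\le\sigma_2(D^2u)\le\Lambda$. Put $\beta=10^{-3}\Lambda^{-2}$. Then
\[
[Du]_{C^\beta(B_5)}\le\exp\{C(n,\Lambda)(1+\osc_{B_{10}}u)\}.
\]
\end{thm}

The existence of some bound under the hypotheses of these theorems is close to what \cite{CZZ,HLT,Lyu,He} give together. Our contribution is its optimal form.

Let us describe the ideas and their origins. Following Li--Wu \cite{LW}, we compare $u$ with the solution $v$ of $\sigma_2(D^2v)=1/4$ having nearly the same boundary values. We bound $v-u$ from below and then use it as the weight in an estimate of Pogorelov type. Such weights go back to Chou--Wang \cite{CW}, and Mooney \cite{M21} used them to prove interior regularity.

Li--Wu propagate the lower bound by barriers. We replace this step by the inequality of mean value type
\[
\log\frac1{(v-u)(0)}\le C(n)\int_{B_2}\Delta v,
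\]
which is the main new ingredient and the source of the linear exponent. The linearized operator degenerates in at most one direction. Sliding paraboloids as in Savin \cite{Savin}, we deduce that the set where $v-u$ is small has a large projection onto a coordinate hyperplane. We then integrate $|D\log(v-u)|$ along the lines over this projection. Its integral is controlled by a logarithmic energy estimate, as in the gradient estimate for minimal graphs \cite{BDM}. Contact sets for this operator were used earlier by Mooney \cite{M25}, and spreading in $n-1$ directions appears in \cite{CZZ}.

It remains to convert the lower bound into a Hessian bound with only polynomial losses and without differentiating $f$. We use a three-point maximum principle, in the tradition of Ishii--Lions \cite{IL}. A three-point maximum principle was applied to \eqref{eq:sigma2} by Hung--Liu--Trudinger \cite{HLT}. We need a weighted version with explicit constants, and we prove it in full.

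We have not optimized the dependence on $\Lambda$. We do not know whether $C^{2,\alpha}$ norms obey a bound like \eqref{eq:main}, and we do not treat the scalar curvature equation, for which see \cite{QY}.

\section{Preliminary Lemmas}

For symmetric matrices write $M[z]=z^TMz$, $M:X=\tr(MX)$ and $|M|^2=M:M$. Let $\Gamma_2=\{M:\tr M>0,\ \sigma_2(M)>0\}$. A function is \emph{admissible} if it is $C^2$ and its Hessian lies in $\Gamma_2$. Put $F_M=(\tr M)I-M$. Then
\[
2\sigma_2(M)=F_M:M=(\tr M)^2-|M|^2,\qquad
\sigma_2(M+X)=\sigma_2(M)+F_M:X+\sigma_2(X).
\]
For a unit vector $e$, let $R=I-2e\otimes e$ be the reflection across $e^\perp$. The first lemma is standard.

\begin{lem}\label{lem:alg}
Let $M,X\in\Gamma_2$ and $A=\tr M$.

\textup{(a)} We have $|M|<A$ and $A^{-1}\sigma_2(M)I\le F_M\le2AI$. Moreover $F_M\ge\frac A4\Pi$, where $\Pi$ is the orthogonal projection onto some hyperplane.

\textup{(b)} We have $F_M:X\ge2\sqrt{\sigma_2(M)\sigma_2(X)}$. Hence $\Gamma_2$ is convex and $\sqrt{\sigma_2}$ is concave on it.

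\textup{(c)} If $Y\ge M$, then $Y\in\Gamma_2$ and $\sigma_2(Y)\ge\sigma_2(M)$.
\end{lem}

\begin{proof}
Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $M$. Since $A^2=|M|^2+2\sigma_2(M)$, we have $|\lambda_i|<A$ and
\[
A-\lambda_i=\frac{A^2-\lambda_i^2}{A+\lambda_i}\ge\frac{\sigma_2(M)}A.
\]
Also $\lambda_2\le A/\sqrt2<3A/4$. This gives (a). By the Cauchy--Schwarz inequality in $\R^2$, $\tr M\tr X\ge|M||X|+2\sqrt{\sigma_2(M)\sigma_2(X)}$, which gives (b). For (c), expand $\sigma_2(M+(Y-M))$.
\end{proof}

Interior gradient estimates for Hessian equations go back to \cite{Tru,CW}; see \cite{He} for rough data. We include a short proof of the version we need.

\begin{lem}\label{lem:grad}
If $u$ is admissible in $B_{10}$ and $\sigma_2(D^2u)\le\Lambda$, then $|Du|\le C(n)(\osc_{B_{10}}u+\sqrt\Lambda)$ in $B_9$.
\end{lem}

\begin{proof}
Fix $x_0\in B_9$, and put $c=32\osc u$ and $L=2nc+\sqrt\Lambda$. With $r=|x-y|$, consider
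\[
u(x)-u(y)-L(2r-r^2)-\tfrac c2|x-x_0|^2\qquad\text{for }|x-x_0|\le\tfrac14,\ r\le\tfrac14.
\]
It suffices to show that this is nonpositive, for then $|Du(x_0)|\le2L$. A positive maximum would be interior, with $r>0$. There let $e=(x-y)/r$, $X=D^2u(x)$ and $Y=D^2u(y)$. Moving $x$ in the direction $z$ and $y$ in the direction $z+te$ gives
\[
X[z]-Y[z+te]+2Lt^2\le c|z|^2.
\]
The choice $z=e$, $t=-1$ gives $X[e]\le-L$. The choice $t=-2e\cdot z$ gives $\tilde X:=X+8L\,e\otimes e-cI\le RYR$. Now $\tr\tilde X>0$ and
\[
\sigma_2(\tilde X)\ge8L(\tr X+L)-(n-1)c(\tr X+8L)\ge4L(\tr X+L)>\Lambda.
\]
Lemma \ref{lem:alg}(c) gives $\sigma_2(Y)>\Lambda$, a contradiction.
\end{proof}

For a point $m$, a unit vector $e$ and $a,b\ge0$, define
\[
S(m,a,b,e)=\int_0^1\big(u_e(m+sbe)-u_e(m-sae)\big)\,ds,\qquad\ell=a+b.
\]
When $a,b>0$, this is the difference of the slopes of two adjacent chords:
\[
S=\frac{u(m+be)-u(m)}b+\frac{u(m-ae)-u(m)}a.
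\]
For $u\in C^2$ we have $S/\ell\to\frac12u_{ee}(m)$ locally uniformly as $\ell\to0$.

\begin{lem}\label{lem:three}
Let $u\in C^2$. Let $\varphi(m)$ and $\psi(\ell)$ be positive $C^2$ functions, with $\psi''\le0$. Suppose that $S-\varphi(m)\psi(a+b)$, as a function of $m$, $a\ge0$, $b\ge0$ and $|e|=1$, has a local maximum equal to zero at a point with $\ell>0$. At that point put
\[
k=\frac{\varphi\psi}\ell,\qquad\theta=\frac{\ell\psi'}\psi,\qquad g=\psi D\varphi,
\]
and assume $0\le\theta<1$ and $|g|<(1-\theta)k$. Then $a,b>0$. Put $\tau_1=b/\ell$, $\tau_2=a/\ell$ and
\[
M=D^2u(m),\quad X_1=D^2u(m-ae),\quad X_2=D^2u(m+be),\quad T=\tau_1\tau_2\ell\psi D^2\varphi.
\]
There are vectors $\nu_1,\nu_2$ with $|\nu_i-e|\le|g|/k$ and $\nu_2-\nu_1=g/k$ such that, for all $z\in\R^n$ and $y_1,y_2\in\R$,
\begin{equation}\label{eq:master}
\sum_{i=1}^2\tau_i\Big(X_i[z-y_ie]+2(1+\theta)k\,y_i\,\nu_i\cdot z-2\theta ky_i^2\Big)\le(M+T)[z].
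\end{equation}
In particular $X_i[e]\le2\theta k$, and $\bar X=\tau_1X_1+\tau_2X_2$ satisfies
\begin{equation}\label{eq:refl}
R\bar XR+2(1-\theta)k\,e\otimes e\le M+T+\frac{2\,g\otimes g}{(1-\theta)k}.
\end{equation}
\end{lem}

\begin{proof}
Suppose $a=0$. The one-sided derivative in $a$ gives $M[e]\le2\theta k$. The derivative in $b$, together with $S=k\ell$, gives $u_e(m+be)-u_e(m)=(1+\theta)kb$. The derivative in $m$ along $e$ then gives $(1+\theta)k-M[e]=g\cdot e$. Thus $(1-\theta)k\le|g|$, contrary to assumption. The case $b=0$ is symmetric.

Write $a_1=a$, $a_2=b$, $\varsigma_1=-1$, $\varsigma_2=1$, and
\[
p_i=m+\varsigma_ia_ie,\qquad Q_i=\frac{u(p_i)-u(m)}{a_i},\qquad S=Q_1+Q_2.
\]
The derivatives in $a_i$ give $\partial_{a_i}Q_i=\theta k$, that is, $\varsigma_iu_e(p_i)=Q_i+a_i\theta k$. The derivative in $e$ shows that $Du(p_2)-Du(p_1)$ is parallel to $e$. Hence
\[
a_2D_mQ_2-a_1D_mQ_1=Du(p_2)-Du(p_1)=(1+\theta)k\ell e.
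\]
The derivative in $m$ gives $D_mQ_1+D_mQ_2=g$. Therefore
\[
D_mQ_i=\varsigma_i(1+\theta)ke+\tau_ig.
\]

Now keep $e$ fixed and move with the constant velocities $\dot m=z$, $\dot a_i=-\varsigma_iy_i$. Then $\dot p_i=z-y_ie$. Differentiating $a_iQ_i=u(p_i)-u(m)$ twice, we get
\[
a_i\ddot Q_i=X_i[z-y_ie]-M[z]+2y_i\big((1+\theta)ke+\varsigma_i\tau_ig\big)\cdot z-2\theta ky_i^2.
\]
By maximality and $\psi''\le0$,
\[
\ddot Q_1+\ddot Q_2\le\psi D^2\varphi[z]-\frac{2\theta}\ell(g\cdot z)(\varsigma_1y_1+\varsigma_2y_2).
\]
Multiplying by $\tau_1\tau_2\ell=\tau_1a_1=\tau_2a_2$ gives \eqref{eq:master} with
\[
\nu_i=e+\frac{\varsigma_ic_i}{(1+\theta)k}\,g,\qquad c_i=\tau_i+\theta(1-\tau_i)\in[0,1].
\]
Since $c_1+c_2=1+\theta$, these vectors have the stated properties.

Taking $z=0$ gives $X_i[e]\le2\theta k$. Taking $y_1=y_2=2e\cdot z$ gives
\[
\bar X[Rz]+4(1-\theta)k(e\cdot z)^2\le(M+T)[z]+4|e\cdot z||g\cdot z|,
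\]
and Young's inequality yields \eqref{eq:refl}.
\end{proof}

The first application is an estimate of Pogorelov type at the level of $C^{1,\beta}$.

\begin{lem}\label{lem:pog}
Let $u$ and $\beta$ be as in Theorem \ref{thm:holder}, and let $B\subset B_8$ be a ball. Let $w\in C^2(\bar B)$ be such that $u+w$ is admissible in $B$ and $w\le0$ on $\partial B$. Suppose that $L\ge1$ bounds $|Du|$ in $B_9$, and $w$ and $|Dw|$ in $B$. Then
\[
(w^+(m))^2\,S(m,a,b,e)\le2\beta^{-2}L^3\ell^\beta\qquad\text{for }m\in B,\ \ell\le1.
\]
\end{lem}

\begin{proof}
The quotient $(w^+)^2S/\ell^\beta$ tends to zero uniformly as $\ell\to0$. Suppose that its supremum $H$ over $m\in\bar B$, $0<\ell\le1$ exceeds $2\beta^{-2}L^3$. Then $H$ is attained at a point where $w>0$. Since $S\le2L$, we have $\ell<1$ there. We use Lemma \ref{lem:three} with $\varphi=H/w^2$ and $\psi=\ell^\beta$, so that $\theta=\beta$.

From $w^2=H\ell^\beta/S\ge H\ell^2/(2L)$ we get $\ell/w\le\beta/L$. Consequently
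\begin{equation}\label{eq:small}
\frac{|g|}k=\frac{2\ell|Dw|}w\le2\beta,\qquad k=\frac{H\ell^{\beta-1}}{w^2}\ge\frac2{\beta^2},
\end{equation}
and the lemma applies. Also
\[
T=-\varepsilon D^2w+\frac{3\tau_1\tau_2}{2k}\,g\otimes g,\qquad0<\varepsilon=\frac{2\tau_1\tau_2\ell S}w\le1.
\]
Put $F=F_M$ and $A=\tr M\ge1$. As $u+w$ is admissible, $F:D^2w\ge-F:M\ge-2\Lambda$. Hence
\begin{equation}\label{eq:upper}
F:(M+T)\le4\Lambda+\frac{3\tau_1\tau_2}{2k}F[g].
\end{equation}

\emph{Step 1: $F$ is small in the directions $\nu_i$.} Contract \eqref{eq:refl} with $F$. Since $F:R\bar XR\ge0$, we obtain $kF[e]\le4\Lambda+3F[g]/k$. By \eqref{eq:small} and $I/A\le F\le2AI$,
\[
A^{-1}\le F[e]\le2\Lambda\beta^2+24\beta^2A\le26\Lambda\beta^2A.
\]
It follows that $F[\nu_i]\le2F[e]+2F[\nu_i-e]\le68\Lambda\beta^2A$. Define
\[
\tilde\nu_i=\frac{\nu_i}{\nu_i\cdot e},\qquad q_i=F[\tilde\nu_i],\qquad s_i=64q_i+\frac{50\Lambda^2}A.
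\]
Since $|\nu_i-e|\le2\beta$, we have $1\le|\tilde\nu_i|^2\le2$ and $A^{-1}\le q_i\le70\Lambda\beta^2A$. The value of $\beta$ then gives
\begin{equation}\label{eq:si}
s_i\le(4480\Lambda+1300\Lambda^3)\beta^2A\le\frac A4,\qquad
2\beta s_i\le228\Lambda^2\beta q_i\le\frac{q_i}3.
\end{equation}

\emph{Step 2: the contradiction.} In \eqref{eq:master} take $y_i=\tilde\nu_i\cdot z$. Then $z-y_ie=P_iz$ with $P_i=I-e\tilde\nu_i^T$, and
\[
2(1+\beta)y_i\,\nu_i\cdot z-2\beta y_i^2=2\big((1+\beta)\nu_i\cdot e-\beta\big)y_i^2\ge1.9\,y_i^2.
\]
Write $F=\sum_jz_j\otimes z_j$ and sum over $z=z_j$. This gives
\[
\sum_i\tau_i\big((P_iFP_i^T):X_i+1.9\,kq_i\big)\le F:(M+T).
\]
Because $g/k=\nu_2-\nu_1$ and $\tau_1+\tau_2=1$,
\[
\tau_1\tau_2k^{-2}F[g]\le\sum_i\tau_iF[\nu_i]\le1.01\sum_i\tau_iq_i.
\]
Together with \eqref{eq:upper}, these inequalities imply
\begin{equation}\label{eq:final}
\sum_i\tau_i\Big((P_iFP_i^T):X_i+\frac k3q_i\Big)\le4\Lambda.
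\end{equation}
On the other hand, Claim \ref{claim} below, the bound $X_i[e]\le2\beta k$ and \eqref{eq:si} give
\[
(P_iFP_i^T):X_i\ge\sqrt{As_i/2}-2\beta ks_i\ge5\Lambda-\frac k3q_i.
\]
This contradicts \eqref{eq:final}.
\end{proof}

\begin{claim}\label{claim}
Let $M,X\in\Gamma_2$ with $\sigma_2(X)\ge1$, and put $A=\tr M$, $F=F_M$. Let $|e|=1$, $\nu\cdot e=1$, $|\nu|^2\le2$ and $P=I-e\nu^T$. If $64F[\nu]\le s\le A/4$, then
\[
(PFP^T+s\,e\otimes e):X\ge\sqrt{As/2}.
\]
\end{claim}

\begin{proof}
Let $\hat\nu=\nu/|\nu|$, $\Pi=I-\hat\nu\otimes\hat\nu$ and $E=F-A\Pi=A\hat\nu\otimes\hat\nu-M$. Then
\[
|E|^2=A^2-2AM[\hat\nu]+|M|^2\le2AF[\hat\nu]\le As/32.
\]
We have $P\Pi=\Pi$ and $P^T\nu=0$, and the operator norm of $P$ is $|\nu|$. Thus
\[
\hat F:=PFP^T+s\,e\otimes e=A\Pi+\hat E,\qquad\hat E=PEP^T+s\,e\otimes e,
\]
where $\hat E[\hat\nu]=s/|\nu|^2\ge s/2$ and $|\hat E|^2\le8|E|^2+2s^2\le3As/4$. The matrix $\hat M=\frac{\tr\hat F}{n-1}I-\hat F$ has positive trace and satisfies $F_{\hat M}=\hat F$. Moreover
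\[
2\sigma_2(\hat M)=\frac{(\tr\hat F)^2}{n-1}-|\hat F|^2
=2A\hat E[\hat\nu]+\frac{(\tr\hat E)^2}{n-1}-|\hat E|^2\ge\frac{As}4.
\]
Now apply Lemma \ref{lem:alg}(b) to $\hat M$ and $X$.
\end{proof}

The second application passes from $C^{1,\beta}$ to $C^{1,1}$ at polynomial cost.

\begin{lem}\label{lem:dini}
Let $u$ be admissible in $B_{10}$, with $h=\sigma_2(D^2u)\ge1$. Suppose that for $x,y\in B_3$ with $|x-y|\le1$,
\[
|Du(x)-Du(y)|\le N|x-y|^\beta,\qquad|h(x)-h(y)|\le\omega_1(|x-y|).
\]
Here $N\ge1$, $0<\beta\le1$, and $\omega_1$ is continuous and nondecreasing with $J=\int_0^1\omega_1(t)\,dt/t<\infty$. Then
\[
\sup_{B_1}\Delta u\le(2Ne^J)^{C(n,\beta)}.
\]
\end{lem}

\begin{proof}
In this proof $C$ depends only on $n$ and $\beta$. For $0<t\le1/2$ put
\[
\mu_0(t)=4\int_1^2\omega_1(st)\,ds+t^{\beta/2}.
\]
This function is $C^1$ and nondecreasing. It satisfies $\mu_0\ge4\omega_1$ and $\int_0^{1/2}\mu_0\,dt/t\le\log E$, where $E=e^{4J+2/\beta}$. By monotonicity, $\mu_0\le1/4$ on $(0,\ell_0]$ with $\ell_0=E^{-4}/2$. For $0<\varepsilon\le1/4$ and $0<\ell\le\ell_0$ define
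\[
\psi(\ell)=\ell^{1-\varepsilon}\exp\Big(-\int_0^\ell\frac{\mu_0(t)}t\,dt\Big),\qquad\mu=\varepsilon+\mu_0(\ell)\le\frac12.
\]
Then $\ell\psi'/\psi=1-\mu$ and $\ell^2\psi''/\psi=-\mu(1-\mu)-\ell\mu_0'\le0$. Also $\ell^{1-\varepsilon}/E\le\psi\le\ell^{1-\varepsilon}$.

Let $\rho=4-|m|^2$ and $q=2/\beta$. Put
\[
A_*=\max_{\bar B_2}\rho^q\Delta u,\qquad H=\sup_{m\in\bar B_2,\ 0<\ell\le\ell_0}\frac{\rho^qS}{\psi(\ell)}.
\]
For some $m,e$ and some small fixed $a,b$ we have $\rho^qS/\ell\ge A_*/(3n)$. We may therefore fix $\varepsilon$ so small that $H\ge A_*/(4n)$. It now suffices to prove $H\le(2NE)^C$.

The quotient tends to zero as $\ell\to0$, so $H$ is attained. Note that $S\le N\ell^\beta\le N$. If $\ell=\ell_0$ at the maximum point, then $H\le4^qNE/\ell_0$ and we are done. Otherwise we use Lemma \ref{lem:three} with $\varphi=H/\rho^q$ and $\theta=1-\mu$. From $H\ell/E\le H\psi=\rho^qS\le\rho^qN$ we get
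\[
\frac S\rho\le N\ell^\beta\Big(\frac{NE}{H\ell}\Big)^{\beta/2}=\delta\ell^{\beta/2}\le\delta\mu,
\qquad\delta:=N\Big(\frac{NE}H\Big)^{\beta/2}.
\]
Since $k=S/\ell\ge H/(E\rho^q)$, we also have
\[
\tr M\le A_*\rho^{-q}\le4nEk,\qquad|g|\le\frac{CS}\rho\le C\delta\mu,\qquad
|T|\le\frac{C\ell S}{\rho^2}\le\frac{C\delta^2\mu^2}k.
\]
We may assume that $k\ge1$ and that $\delta$ is smaller than any given positive constant depending on $n,\beta$; otherwise $H\le(2NE)^C$ already. Then $|g|<\mu k$, and \eqref{eq:refl} gives
\begin{equation}\label{eq:reflB}
R\bar XR+2\mu k\,e\otimes e\le M+\vartheta I,\qquad\vartheta=C\delta^2\mu/k.
\end{equation}

By concavity, $\sigma_2(\bar X)\ge\max\{1,\sigma_2(M)-\omega_1(\ell)\}$. Let $t=\tr\bar X-\bar X[e]>0$. Then
\[
1\le\sigma_2(\bar X)\le t\bar X[e]+t^2/2\le2kt+t^2/2,
\]
so $kt\ge1/4$. Apply Lemma \ref{lem:alg}(c) to \eqref{eq:reflB}. We find
\[
\sigma_2(M)+\frac\mu4\le\sigma_2(\bar X)+2\mu kt\le\sigma_2(M+\vartheta I)\le\sigma_2(M)+CE\delta^2\mu.
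\]
Thus $\delta^2\ge1/(4CE)$, which again gives $H\le(2NE)^C$.
\end{proof}

\section{Mean value inequality}

This section contains the estimate responsible for the linear exponent.

\begin{thm}\label{thm:mean}
Let $v$ be smooth and admissible in $B_3\subset\R^n$, with $\sigma_2(D^2v)\ge1/4$. Let $w\in C^2(B_3)$ be positive and satisfy $F_{D^2v}:D^2w\le-1/2$. Then
\begin{equation}\label{eq:mean}
\log\frac1{w(0)}\le C(n)\int_{B_2}\Delta v\,dx\le C'(n)\osc_{B_3}v.
\end{equation}
\end{thm}

We use two classical facts about a convex function $\Phi$. First, it has a second order Taylor expansion almost everywhere (Alexandrov). Second, $\det D^2\Phi\,dx$ is the absolutely continuous part of its Monge--Amp\`ere measure \cite[Section 4]{McC}. In particular, $\int_Z\det D^2\Phi\le|D\Phi(Z)|$ for every Borel set $Z$ of points with such an expansion. Let $\pi_j:\R^n\to\R^{n-1}$ be the map that deletes the $j$-th coordinate.

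\begin{lem}\label{lem:proj}
Let $w\in C^2(\bar B_1)$ be positive. Suppose that at every point there are a symmetric matrix $\mathsf a$ and an orthogonal projection $\Pi$ onto a hyperplane such that
\[
\mathsf a:D^2w\le0,\qquad\mathsf a\ge\Pi/4,\qquad\tr\mathsf a\le n.
\]
Then $G=\{x\in\bar B_1:w(x)\le2w(0)\}$ satisfies $\max_j|\pi_jG|\ge c(n)>0$, where $|\cdot|$ is Lebesgue measure in $\R^{n-1}$.
\end{lem}

\begin{proof}
Normalize $w(0)=1$ and put
\[
\Psi(x)=\frac{|x|^2}2+\frac{w(x)}8,\qquad\Phi(y)=\max_{x\in\bar B_1}\big(x\cdot y-\Psi(x)\big).
\]
The maximizing points are the minimizers of $w(x)+4|x-y|^2$. For $|y|<1/4$, this function is at most $5/4$ at the origin and exceeds $9/4$ on $\partial B_1$. So its minimizers are interior points and lie in $G$.

Let $Z\subset B_{1/4}$ be a Borel set of full measure on which the convex function $\Phi$ has a second order expansion. For $y\in Z$, the maximizing point is $x=D\Phi(y)\in G$. The nonnegative function $\Psi(x')+\Phi(y')-x'\cdot y'$ vanishes at $(x,y)$. Hence
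\begin{equation}\label{eq:dual}
D^2\Psi(x)[\xi]+D^2\Phi(y)[\zeta]\ge2\xi\cdot\zeta\qquad\text{for all }\xi,\zeta\in\R^n.
\end{equation}
In particular $D^2\Psi(x)\ge0$, and so
\[
\Pi:D^2\Psi\le4\,\mathsf a:D^2\Psi\le4\tr\mathsf a\le4n.
\]
For $\zeta$ in the range of $\Pi$, take $\xi=\zeta/(4n)$ in \eqref{eq:dual}. This gives $D^2\Phi(y)[\zeta]\ge|\zeta|^2/(4n)$. So the nonnegative matrix $D^2\Phi(y)$ has $n-1$ eigenvalues that are at least $1/(4n)$. If $\Phi^{(j)}$ is this matrix with row and column $j$ deleted, then
\begin{equation}\label{eq:minors}
\sum_{j=1}^n\det\Phi^{(j)}=\sigma_{n-1}(D^2\Phi)\ge(4n)^{1-n}\qquad\text{on }Z.
\end{equation}

The restriction of $\Phi$ to a hyperplane $\{y_j=t\}$ is convex. At points of $Z$ its Hessian is $\Phi^{(j)}$, and its gradient $\pi_jD\Phi$ belongs to $\pi_jG$. Therefore
\[
\int_{Z\cap\{y_j=t\}}\det\Phi^{(j)}\le|\pi_jG|.
\]
Integrate over $|t|<1/4$, sum over $j$ and use \eqref{eq:minors}. We obtain $\sum_j|\pi_jG|\ge2(4n)^{1-n}|B_{1/4}|$.
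\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Let $F=F_{D^2v}$ and $V=-\log w$. Then
\[
F:D^2V\ge F[DV]+\tfrac12e^V.
\]
Take a cutoff $\eta\in C_c^\infty(B_2)$ equal to one on $B_{3/2}$. Since $F$ is divergence free,
\[
\int\eta^2\big(F[DV]+\tfrac12e^V\big)\le-2\int\eta\,D\eta\cdot FDV\le\frac12\int\eta^2F[DV]+2\int F[D\eta].
\]
By Lemma \ref{lem:alg}(a), $F[D\eta]\le C\Delta v$ and
\[
|DV|\le2\sqrt{\Delta v\,F[DV]}\le\Delta v+F[DV].
\]
Since $V^+\le e^V$, we conclude that
\begin{equation}\label{eq:energy}
\int_{B_{3/2}}(|DV|+V^+)\le C\int_{B_2}\Delta v.
\end{equation}

Lemma \ref{lem:proj} applies with $\mathsf a=F/\Delta v$. Choose $j$ with $|\pi_jG|\ge c(n)$. For $x'\in\pi_jG$, the segment $I_{x'}=\{x:\pi_jx=x',\ |x_j|\le1\}$ lies in $B_{3/2}$ and meets $G$. Thus
\[
V(0)-\log2\le\max_{I_{x'}}V\le\int_{I_{x'}}(|DV|+V^+).
\]
Integrating over $\pi_jG$ and using \eqref{eq:energy}, we get $V(0)\le\log2+C\int_{B_2}\Delta v$. The term $\log2$ can be absorbed because $\Delta v\ge1/\sqrt2$.

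For the second inequality in \eqref{eq:mean}, take $0\le\chi\in C_c^\infty(B_3)$ equal to one on $B_2$, and write $\int\chi\Delta v=\int(v-\inf v)\Delta\chi$.
\end{proof}

\section{Proof of the theorems}

Put $K=1+\osc_{B_{10}}u$. In this section $C$ depends only on $n$ and $\Lambda$. By Lemma \ref{lem:grad}, $|Du|\le CK$ in $B_9$.

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Let $0<\varepsilon\le1$, and choose a smooth $\phi$ with $u\le\phi\le u+\varepsilon$ on $\partial B_8$. By Caffarelli--Nirenberg--Spruck \cite[Theorem 3]{CNS}, there is an admissible $v\in C^\infty(\bar B_8)$ with
\[
\sigma_2(D^2v)=1/4\ \text{ in }B_8,\qquad v=\phi\ \text{ on }\partial B_8.
\]
Lemma \ref{lem:alg}(b) gives $F_{D^2v}:D^2(v-u)\le\frac12-1$. Hence $v-u$ has no interior minimum, and $v>u$ in $B_8$. Since $v$ is subharmonic, $v\le\sup u+1$, and so $\osc v\le K$. Theorem \ref{thm:mean}, applied about each point of $B_5$, gives
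\begin{equation}\label{eq:sep}
v-u\ge\delta:=e^{-CK}\qquad\text{in }B_5.
\end{equation}
This $\delta$ does not depend on $\varepsilon$, and we fix $\varepsilon=\delta/4$.

Next we construct the weight. For $0<s<1$, let $v_s$ be the convolution of $v$ with a nonnegative radial mollifier supported in $B_s$. On $\bar B_{8-s}$ it is admissible, $v_s\ge v$, and $|Dv_s|\le CK/s$. For $x,x_0\in\partial B_8$ we have
\[
|x-x_0|\le\sqrt s+\frac{|x-x_0|^2}{\sqrt s}=\sqrt s+\frac{2x_0\cdot(x_0-x)}{\sqrt s}.
\]
So the affine function
\[
x\mapsto u(x_0)+\varepsilon+CK\Big(\sqrt s+\frac{2x_0\cdot(x_0-x)}{\sqrt s}\Big)
\]
lies above $v$ on $\partial B_8$. It therefore lies above $v$ in $B_8$ and above $v_s$ in $\bar B_{8-s}$. Evaluating at $x=(1-s/8)x_0$ gives
\[
v_s-u\le\delta/4+C_1K\sqrt s\qquad\text{on }\partial B_{8-s},
\]
with $C_1=C_1(n,\Lambda)\ge1$. Choose $\sqrt s=\delta/(4C_1K)$ and put $w=v_s-u-\delta/2$. Then $w\le0$ on $\partial B_{8-s}$, and $w\ge\delta/2$ in $B_5$ by \eqref{eq:sep}. Lemma \ref{lem:pog} applies with $B=B_{8-s}$ and $L=e^{CK}$. It gives
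\begin{equation}\label{eq:S}
S(m,a,b,e)\le N_0\ell^\beta\qquad\text{for }m\in B_5,\ \ell\le1,\qquad N_0=e^{CK}.
\end{equation}

Let $l_m$ be the first order Taylor polynomial of $u$ at $m$. With $a=0$, \eqref{eq:S} says that $u-l_m\le N_0r^{1+\beta}$ in $B_r(m)$ for $r\le1$. The function $u-l_m$ is subharmonic and vanishes at $m$, so its mean over $B_r(m)$ is nonnegative. Hence the mean of $|u-l_m|$ over $B_r(m)$ is at most $2N_0r^{1+\beta}$.

Let $m,m'\in B_5$ with $r=|m-m'|\le1/2$. Since $B_r(m)\subset B_{2r}(m')$, the affine function $l_m-l_{m'}$ has mean absolute value at most $CN_0r^{1+\beta}$ on $B_r(m)$. Thus $|Du(m)-Du(m')|\le CN_0r^\beta$. For $r>1/2$ use the gradient bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:holder} and the gradient bound, there is $N=e^{CK}\ge1$ such that
\[
|(x,u(x),Du(x))-(y,u(y),Du(y))|\le N|x-y|^\beta\qquad\text{for }x,y\in B_3.
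\]
Therefore $h(x)=f(x,u(x),Du(x))$ has the modulus of continuity $\omega_1(r)=\min\{\omega(Nr^\beta),\Lambda\}$ in $B_3$, and
\[
J=\int_0^1\frac{\omega_1(r)}r\,dr=\frac1\beta\int_0^N\frac{\min\{\omega(t),\Lambda\}}t\,dt
\le\frac1\beta\Big(\int_0^1\frac{\omega(t)}t\,dt+\Lambda\log N\Big).
\]
We may assume that the right side is finite. Lemma \ref{lem:dini} and $|D^2u|<\Delta u$ now give \eqref{eq:main}.
\end{proof}

\section{Appendix}

We show that the estimates are optimal. For a function of $(x_1,x_2)$ alone, $\sigma_2(D^2u)$ is the determinant of the Hessian in these two variables. So planar examples serve in every dimension.

\subsection{Dependence on the oscillation}
Sharpness in the plane is known; see \cite{WY2}. Here is an explicit family, the partial Legendre transform of the harmonic function $\varepsilon\cosh p\cos y$. For $|x|,|y|\le1$ and $0<\varepsilon\le1/2$, put
\[
c=\varepsilon\cos y,\qquad r=\sqrt{x^2+c^2},\qquad U=x\operatorname{arsinh}(x/c)-r.
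\]
Then $U_x=\operatorname{arsinh}(x/c)$, $U_y=r\tan y$, and
\[
U_{xx}=\frac1r,\qquad U_{xy}=\frac{x\tan y}r,\qquad U_{yy}=r\sec^2y-\frac{c^2\tan^2y}r.
\]
So $U$ is convex and $\det D^2U=1$. The function $u=100\,U(x_1/10,x_2/10)$ solves $\sigma_2(D^2u)=1$ in $B_{10}$, and
\[
\osc u+\sup|Du|\le C\log\frac1\varepsilon,\qquad u_{11}(0)=\frac1\varepsilon,\qquad[Du]_{C^\beta(B_5)}\ge C^{-1}\varepsilon^{-\beta}.
\]
The last bound comes from comparing $u_1$ at $0$ and at $(10\varepsilon,0,\dots,0)$. Letting $\varepsilon\to0$ shows that the linear exponents in Theorems \ref{thm:main} and \ref{thm:holder} cannot be lowered.

\subsection{Dependence on the modulus of continuity}
It is known that continuity of $f$ does not suffice even in the plane; see \cite{JW} and the references there. We give a quantitative version. Let $\omega$ be continuous, concave and nondecreasing, with $\omega(0)=0$ and $\omega(1)\le1$. We construct smooth admissible functions $u_N$ on $B_{10}$ such that $f_N=\sigma_2(D^2u_N)$ takes values in $[1,4]$ and has modulus of continuity $\omega$, while
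\begin{equation}\label{eq:example}
\osc u_N\le C,\qquad|D^2u_N(0)|\ge\exp\Big(c\int_{4^{-N}}^1\frac{\omega(t)}t\,dt\Big).
\end{equation}
Here $c$ and $C$ are absolute positive constants.

Fix a small $c_1\in(0,1)$ and $a_0=1$. Define recursively
\[
s_k=4^{-k}a_k^{-1/2},\qquad\varepsilon_k=c_1\omega(s_k),\qquad a_{k+1}=(1+\varepsilon_k)a_k.
\]
Then $s_0=1$ and $1/6\le s_{k+1}/s_k\le1/4$. For $p=(x,y)$ put
\[
P_k(p)=\tfrac12(a_kx^2+a_k^{-1}y^2),\qquad T_kp=4^k(a_k^{1/2}x,a_k^{-1/2}y).
\]
Take $\chi\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$, and set
\[
U_N(p)=P_0(p)+\sum_{k<N}\chi(T_kp)\big(P_{k+1}(p)-P_k(p)\big).
\]
Since $|T_{k+1}p|\ge2|T_kp|$, the rings $\{1/2<|T_kp|<1\}$ are disjoint. Outside them, $D^2U_N$ equals one of the matrices $D^2P_k$. On the $k$-th ring, $k<N$, in the coordinates $Y=T_kp$,
\[
16^kU_N=\frac{|Y|^2}2+\frac{\varepsilon_k}2\chi(Y)\Big(Y_1^2-\frac{Y_2^2}{1+\varepsilon_k}\Big).
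\]
So $U_N$ is convex when $c_1$ is small, and $\det D^2U_N=1+\sum_{k<N}h_k(T_kp)$. Here $h_k$ vanishes outside $\{1/2<|Y|<1\}$, and $|h_k|+|Dh_k|\le C\varepsilon_k$. The operator norm of $T_k$ is $1/s_k$. By the concavity and monotonicity of $\omega$,
\[
|h_k(T_kp)-h_k(T_kp')|\le Cc_1\omega(s_k)\min\{1,|p-p'|/s_k\}\le Cc_1\omega(|p-p'|).
\]
At each point at most one summand is nonzero. Thus, for small $c_1$, the function $u_N=\sqrt2\,U_N(x_1,x_2)$ has $1\le f_N\le4$, and $f_N$ has modulus $\omega$. Finally, $|U_N|\le P_0+C\sum_k16^{-k}$, and $\partial_{11}u_N(0)=\sqrt2\,a_N$ with
\[
\log a_N\ge\frac{c_1}2\sum_{k<N}\omega(s_k)\ge\frac{c_1}{2\log6}\int_{s_N}^1\frac{\omega(t)}t\,dt.
\]
Since $s_N\le4^{-N}$, this proves \eqref{eq:example}.

Taking $\omega(t)=t^\alpha$ with $\alpha\to0$ shows that the integral must enter the exponent of \eqref{eq:main} linearly. If the integral diverges, then $|D^2u_N(0)|\to\infty$, and no interior estimate is possible.

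\end{document}
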